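\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{fullpage}

\title[Equations in mapping class groups]{A polynomial bound on compressed solutions of equations in mapping class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\DeclareMathOperator\Mod{Mod}
\DeclareMathOperator\poly{poly}
\newcommand\Z{\mathbb Z}
\newcommand\cL{\mathcal L}
\newcommand\cG{\mathcal G}
\newcommand\cK{\mathcal K}
\newcommand\cM{\mathcal M}
\newcommand\step[2]{\smallskip\noindent{\em Step\/} #1: #2.}

\begin{document}

\begin{abstract}
We prove that a solvable system of equations in the mapping class group of a fixed surface has a solution computed by a straight-line program of polynomial size. The Diophantine problem in this group belongs to NP. It is NP-complete whenever the surface carries a pseudo-Anosov class, in particular in the braid groups on three or more strands.
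\end{abstract}

\maketitle

\section{Introduction}

Fix a group $G$ with a finite generating set. A {\em system of equations} in $G$ is a finite list of conditions $W=1$, where $W$ is a word in generators, unknowns and their inverses. Its {\em length} is the total length of these words. The Diophantine problem asks whether a given system has a solution. A closely related question is how large the smallest solution can be.

The Diophantine problem was solved for free groups by Makanin \cite{Mak}, for torsion-free hyperbolic groups by Rips and Sela \cite{RS}, and for all hyperbolic groups by Dahmani and Guirardel \cite{DG}. The published upper bound for its complexity in these groups is PSPACE \cite{DGH,DE,CE}. More is known for quadratic equations, where each unknown occurs twice. In free groups their solvability is NP-complete \cite{KLMT}, and Lysenok and Myasnikov \cite{LM} gave a polynomial bound on the length of a shortest solution. These results were extended to torsion-free hyperbolic groups in \cite{KMTV}.

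For arbitrary systems there is no polynomial bound on length, as the equations $x_0=a$, $x_{i+1}=x_i^2$ show. Following Plandowski and Rytter \cite{PR} (see also \cite{DKM}), one measures compressed size instead. A {\em straight-line program}, or simply a {\em program}, is a sequence of group elements, each of which is a generator, the inverse of an earlier term, or the product of two earlier terms. Its {\em size} is the number of terms.

In this paper we treat mapping class groups. Let $S$ be a compact connected oriented surface with finitely many marked points. Let $\Mod(S)$ be the group of isotopy classes of orientation-preserving homeomorphisms that fix the boundary pointwise and permute the marked points. The disk gives the braid groups. Conjugacy in $\Mod(S)$ was solved by Hemion \cite{Hem}, and a linear bound on conjugators is due to Masur and Minsky \cite{MM2} and Tao \cite{Tao}. For general systems we know of no published decision procedure outside the cases where the group is virtually free or a central extension of such a group \cite{DG,Lia}. We obtain the following bound.

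\begin{theorem}\label{thm:bound}
For every $S$ there is a polynomial $p$ with the following property. Every solvable system of length $n$ in $\Mod(S)$ has a solution computed by a program of size at most $p(n)$. In particular, it has a solution of word length at most $2^{p(n)}$.
\end{theorem}

The proof does not verify a solution by evaluating it. It supplies a separate certificate, and so it also determines the complexity.

\begin{theorem}\label{thm:np}
For every $S$, the Diophantine problem in $\Mod(S)$ is in NP. It is NP-complete if $\Mod(S)$ contains a pseudo-Anosov class.
\end{theorem}

Thus, on a fixed surface, there are short certificates that a mapping class is a product of $k$ commutators or of $k$ conjugates of a given Dehn twist ($k$ in unary), and that two programs compute the same class. The polynomials depend on $S$ and are not made explicit. Inequations are not treated.

The proof has three parts. Sections \ref{sec:quadratic}--\ref{sec:twisted} bound solutions in groups acting on trees with finite stabilizers, under a condition in a fixed finite quotient. We know no published reference for this bound and prove it in full. At a suitable scale, a long solution is governed by equations that are either removable or quadratic. The quadratic ones are shortened with the economical normal forms of \cite{LM}. The removal of redundant relations is a quantitative relative of Gaboriau's theorem on independent generators \cite{Gab}.

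In Section \ref{sec:canonical} we lift a system in a mapping class group to a group acting on a tree. The scheme is that of \cite{RS,DG}. Canonical cylinders in the curve graph appear in \cite{DF,PSZ}; we give a short construction suited to our bounds. After the lift, only relations between reducible mapping classes remain. In Sections \ref{sec:cutting} and \ref{sec:proof} we cut these into equations on simpler surfaces, using an isoperimetric inequality of Webb \cite{W2}, and repeat until only linear equations over $\Z$ are left.

We write $\poly$ for a polynomial depending only on the fixed data. A program for an element of a fixed finite-index subgroup can be rewritten in the generators of that subgroup at the cost of a constant factor, by keeping one copy of each term for each coset. We use this without comment.

\section{Quadratic equations with constraints}\label{sec:quadratic}

In this section and the next, $\cL$ is an alphabet, possibly infinite, with an involution $\ell\mapsto\bar\ell$ that may have fixed points. We put $U=\langle\cL\mid\ell\bar\ell=1\rangle$ and fix a homomorphism $\rho\colon U\to Q$ to a finite group. Constants and polynomials depend on $|Q|$ only. Every value of $\rho$ is attained on a word of length less than $|Q|$. An equation holds {\em literally} if its two sides spell the same word before any cancellation.

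\begin{proposition}\label{prop:quadratic}
Consider a system in which each of $m$ variables occurs exactly twice and the coefficients have total length $c$. Suppose that words $\lambda(x)$ satisfy it literally. Then it has a solution in $U$ with the same values of $\rho$ and with all lengths at most $2^{\poly(m)}(c+1)$.
\end{proposition}

To preserve $\rho$ we need to know that the orbits of surface automorphisms on homomorphisms to $Q$ have small diameter. We prove this without classifying the orbits. Collecting equal factors is a device from the stability theorems of \cite{DT,EVW}. The {\em norm} of a homomorphism of free groups with given bases is the largest length of the image of a basis letter.

\begin{definition}
A {\em factor} is one of the words $[x,y]$, $x^2$, $z^{-1}c^{\pm1}z$, or a single {\em idle} variable or coefficient, which stands for the empty word. Here $x,y,z$ are variables and $c$ is a coefficient. Every letter has a label in $Q$, so there are finitely many {\em kinds} of factors.

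A {\em row} is a finite sequence of factors with disjoint sets of letters. It determines the free group on its letters, the product of its factors, and a homomorphism $\mu$ to $Q$. An {\em isomorphism} of rows is an isomorphism of the free groups that respects the product and $\mu$, and maps the coefficients bijectively onto the coefficients.
\end{definition}

\begin{lemma}\label{lm:rows}
Let $\theta$ be an isomorphism of rows with $m$ letters. Then there is an isomorphism of norm $2^{\poly(m)}$ between the same rows that agrees with $\theta$ on the coefficients.
\end{lemma}

\begin{proof}
Colour both $c$ and $\theta(c)$ by the kind of the factor containing $\theta(c)$. For the moment, regard the colour as part of the kind and require isomorphisms to preserve it. There are still finitely many kinds.

A factor $E_2$ can be moved to the left past $E_1$ by the identity $E_1E_2=E_2(E_2^{-1}E_1E_2)$. Here we conjugate the variables $x,y$ of $E_1$ by $E_2$, or replace its $z$ by $zE_2$. This move and its inverse have bounded norm, and the kind of $E_2$ does not change.

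A {\em packet} is a sequence of $|Q|$ factors of one kind. Its product is killed by $\mu$, so packets can be permuted without changing any kinds. A sufficiently long row contains $|Q|$ factors of one kind, and we can move them to the left end one by one. Hence $O(m^2)$ moves bring a row to a {\em normal form} $(\nu,t)$, consisting of $\nu_\kappa$ packets of each kind $\kappa$ followed by a tail $t$ from a finite set.

Order normal forms lexicographically, first by the vector $\nu$ and then by $t$. The set of those isomorphic to a smaller one is closed under adding packets. By Dickson's lemma, it is obtained from a finite subset by adding packets. For each member of this subset fix an isomorphism to a smaller normal form. A normal form that is not the least in its isomorphism class can now be decreased by $O(m^2)$ moves and one of these isomorphisms. There are only $\poly(m)$ normal forms with $m$ letters. So both rows reach the same normal form in $\poly(m)$ steps, each of bounded norm in both directions.

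The resulting isomorphism differs from $\theta$ on the coefficients by a permutation of coefficients lying in factors of the same kind in the second row. It remains to realize a transposition of two such coefficients by an automorphism of norm $2^{O(m)}$. For idle ones this is trivial. Otherwise make the two factors adjacent and use the identity
$$
z_1^{-1}c_1^{\varepsilon}z_1\,z_2^{-1}c_2^{\varepsilon}z_2=z_2^{-1}c_2^{\varepsilon}z_2\,z^{-1}c_1^{\varepsilon}z,\qquad z=c_1^{-\varepsilon}z_1z_2^{-1}c_2^{\varepsilon}z_2 ,
$$
in which $\mu(z)=\mu(z_1)=\mu(z_2)$. Then undo the moves.
\end{proof}

A {\em quadratic system} $R$ is a list of words $R_1,\dots,R_k$, not necessarily reduced, in which each variable $x\in X$ occurs twice and each formal coefficient $c\in C$ occurs once. Gluing polygons labelled $R_i$ along the variables gives a surface whose boundary components are labelled by words in $C$. We call $R$ {\em connected} if this surface is connected.

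Suppose that $x^{-1}d$ is a subword of some $R_i^{\pm1}$, where $x\in X^{\pm1}$ and $d$ does not involve $x$. A {\em slide} applies the automorphism $x\mapsto dx$ and cancels $d^{-1}d$ at this place. It cuts off a part of one polygon and pastes it along $x$. So it changes neither the surface nor the boundary labels.

\begin{lemma}\label{lm:slides}
Let $R'$ be obtained by slides from a connected quadratic system $R$ of total length $m$, and let $\theta$ be the resulting automorphism of the free group $F_{X\cup C}$. Let $\mu\colon F_{X\cup C}\to Q$ kill $R'$. Then there is an endomorphism $\psi$ of norm $2^{\poly(m)}$ that fixes $C$, maps $R$ into the normal closure of $R'$, and satisfies $\mu\psi=\mu\theta$.
\end{lemma}

\begin{proof}
Merge the polygons along a spanning tree. This identifies the quotient of $F_{X\cup C}$ by $R_2,\dots,R_k$ with a free group $F_{Y\cup C}$, where $Y\subseteq X$, and turns $R_1$ into a quadratic word $W$. The quotient map has norm at most $m$. Do the same for $R'$. Then $\theta$ induces an isomorphism $F_{Y\cup C}\to F_{Y'\cup C}$ that fixes $C$ and takes $W$ to $W'$.

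By \cite[Section 3, Corollary 3.11]{LM}, an automorphism of polynomial norm takes $W$ to a conjugate of a standard word. A standard word is a product of commutators or of squares, followed by $c_1z_2^{-1}c_2z_2\cdots z_l^{-1}c_lz_l$, where the $c_i$ are the boundary labels. By the same result, an automorphism whose inverse has polynomial norm does this for $W'$.

The two words have the same boundary labels up to order, conjugation and inversion. These labels are part of a basis of $F_C$, and we pass to that basis. Add a variable $z$, fixed by $\theta$ and killed by $\mu$, and replace $W,W'$ by $z^{-1}Wz$, $z^{-1}W'z$. Absorb the conjugators into $z$ and the $z_i$, and conjugate the other variables by $z$. Both words become products of factors, and we declare the unused letters idle. All these changes have norm $2^{\poly(m)}$.

Label the two rows by $\mu\theta$ and $\mu$. Then $\theta$ is an isomorphism of rows fixing the coefficients. Replace it by the isomorphism of Lemma \ref{lm:rows}, return to the original letters, and kill $z$.
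\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:quadratic}]
Discard the equations without variables, and replace each maximal coefficient word by a formal coefficient. Writing $A=B$ as $A^{-1}B$, we get a quadratic system $R$ of length $O(m)$. We may assume it connected.

We perform slides and gradually {\em retire} the variables. A {\em block} is a word in formal coefficients and retired variables, and it carries a word over $\cL$ representing its value. These words and the words of the active variables will always satisfy the equations literally. Let $c'$ be the total length carried by the blocks. Initially $c'=c$.

If some active variable has length at most $c'$, retire it. This at most triples $c'$. Otherwise take an equation containing an active variable. Both sides then contain one, so the equation reads $bxA=b'yB$, with blocks $b,b'$ and active $x,y\in X^{\pm1}$. We may assume that the word of $b$ is a prefix of the word of $b'$. Rewrite the equation as $xA=dyB$, where $d=b^{-1}b'$ carries the remainder. The word of $x$ begins with that of $d$.

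{\em Case\/} 1: $y\ne x^{\pm1}$. Slide $x\mapsto dx$. Now one of $x,y$ is a prefix of the other, and we slide $x\mapsto yx$ or $y\mapsto xy$.

{\em Case\/} 2: $y=x$. If $d$ carries a nonempty word, slide $x\mapsto dx$. Otherwise the word of $x$ is irrelevant. Replace it by a word of length less than $|Q|$ with the same value of $\rho$, and retire $x$.

{\em Case\/} 3: $y=x^{-1}$. After the slide $x\mapsto dx$, the word of $x$ equals its own inverse. So it is $ue\bar u$, where $e$ is empty or a fixed point of the involution. Replace $u$ by a word of length less than $|Q|$ with the same value of $\rho$, and retire $x$.

Each step either retires a variable, or shortens the active variables without increasing $c'$. We end with a system $R'$, an automorphism $\theta$, and a solution $\lambda'$ of $R'$ with lengths $O(3^m(c+1))$, such that $\rho\lambda'\theta=\rho\lambda$. Apply Lemma \ref{lm:slides} with $\mu=\rho\lambda'$. The required solution is $\lambda'\psi$.
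\end{proof}

\section{Shortening solutions in free products}\label{sec:shortening}

\begin{theorem}\label{thm:free}
Let $G$ be a free product of finite groups and a free group, generated by the elements of the finite factors and a free basis. Let $\rho\colon G\to Q$ be a homomorphism to a finite group. If a system of length $n$ has a solution $h$, then it has a solution $h'$ with $\rho h'=\rho h$ computed by a program of size $\poly(n)$. The polynomial depends only on $|Q|$.
\end{theorem}

We may assume that each equation either sets an unknown equal to a generator or to $1$, or has the form $xyz=1$. In the last case, the normal forms of the three values are $ac_1b^{-1}$, $bc_2d^{-1}$, $dc_3a^{-1}$, where the $c_i$ are generators or empty and $c_1c_2c_3=1$ in $G$. Take these as new equations, with unknowns $a,b,d$. They are solvable in the group $U$ whose alphabet is the generating set of $G$, and their solutions project to solutions of the original system. So we assume $G=U$, with equations of the same three forms.

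Among the solutions with the prescribed values of $\rho$, choose one of least total length $L$. Represent each value by a segment, called a {\em section}, divided into unit edges that spell the reduced word. In an equation $xyz=1$ the three words are $a\bar b$, $b\bar d$, $d\bar a$. Each pair of cancelling subwords gives a {\em band}: a label-preserving isometry between two segments, its {\em bases}. Let $m=O(n)$ bound the number of sections and bands.

A {\em relabelling} assigns elements of $U$ to the oriented unit edges, with inverse elements on opposite edges. The label of a segment is the product along it. A relabelling is {\em admissible} if the two bases of each band have the same label, the sections of constants keep their labels, and every section keeps its value of $\rho$. An admissible relabelling gives a solution, so the labels of the sections have total length at least $L$.

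The first lemma is a version of the classical bound on the exponent of periodicity \cite{KoP,DGH}.

\begin{lemma}\label{lm:period}
There is $D=2^{\poly(m)}$ such that, for every $q\ge1$, no segment of length $Dq$ has period $q$.
\end{lemma}

\begin{proof}
A {\em run} is a maximal segment of period $q$ and length at least $2q$. Distinct runs overlap in fewer than $q$ edges. The endpoints of the bases cut the runs into {\em pieces}. Only $O(m)$ pieces are not whole runs; call them {\em special}.

If a run meets a base in at least $2q$ edges, then the band maps this intersection onto a similar intersection in the other base. This gives a homogeneous linear equation on the lengths of the pieces. Equations without special pieces just equate two lengths. After these identifications, $O(m^2)$ equations remain, with coefficients $0,\pm1$. They involve $O(m^2)$ unknowns, and the other unknowns are free. By the theorems of Cramer and Carath\'eodory, the vector of lengths is a nonnegative combination of nonnegative integer solutions with entries $2^{\poly(m)}$, and only $O(m^2)$ of these contribute to any given piece.

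Suppose that some piece is longer than $2^{\poly(m)}q$, for a large enough polynomial. Then one of these solutions $v\ne0$ has coefficient at least $(|Q|+2)q$. From each piece $P$ delete $|Q|q\,v(P)$ consecutive letters at distance at least $q$ from its ends. The deleted words are $|Q|$-th powers, so $\rho$ kills them. Corresponding periodic parts of two bases lose the same number of periods, so the bands still match. This contradicts the minimality of $L$. Since a run has $O(m)$ pieces, the lemma follows.
\end{proof}

\begin{lemma}\label{lm:tiles}
Let $\mathcal B$ be a set of $O(m)$ restrictions of bands. Let $Z$ be a set of $O(m)$ points that contains the endpoints of the sections and of the bases of $\mathcal B$. After $O(m)$ points are added to $Z$, the orbit of $Z$ under $\mathcal B$ cuts the sections into {\em tiles} with the following properties. The tiles fall into $O(m)$ classes under $\mathcal B$, and any tile carried to its own reverse is a unit edge.
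\end{lemma}

\begin{proof}
The maps of $\mathcal B$ take tiles onto tiles. Follow an endpoint of a tile along its orbit until it first reaches $Z$. The whole tile is carried along, so every class contains a tile with an endpoint in $Z$. A reversed tile has odd length, since its word is reduced. For each reversed class, add to $Z$ the endpoints of the middle edge of one tile. Only these middle edges can then be reversed.
\end{proof}

We now look for redundancy among the bands. A {\em link} consists of a unit edge in the first base of a band and its image. It joins each orientation of the first edge to the corresponding orientation of the second. Every band has two {\em ends}, and we number all the ends. The {\em depth} of a link is its distance to the nearer end of its band. The link {\em belongs} to that end, or to the end with the greater number in case of a tie. Order the links by decreasing depth, and links of equal depth by the numbers of their ends.

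A {\em chain} is a sequence of oriented unit edges in which neighbours are joined by links. If these links have depth at least $t$, then the chain carries along the $t$-neighbourhood of its first edge. A link is {\em superfluous} if its edges are joined by a chain of earlier links.

\begin{lemma}\label{lm:superfluous}
If a link belonging to the end $j$ is superfluous, then so is every link of smaller depth belonging to $j$.
\end{lemma}

\begin{proof}
Let the link have depth $t$, and orient it towards $j$. Advance all edges of its chain by $u$ steps, where $0<u\le t$. We get a chain whose links have depth at least $t-u$. Equality occurs only for a link that pointed to an end $i$ at distance $t$. Then $i<j$, because that link was earlier.
\end{proof}

If the end $j$ has superfluous links, let $t_j$ be their greatest depth. Fix a chain of earlier links for the link of depth $t_j$, oriented towards $j$. Each link of this chain points to an end $i$ of its own band, at some distance $t_j+d$ with $d\ge0$. Call $d$ an {\em offset of $i$ for $j$}. If $d=0$, then $i<j$. Two offsets $d<d'$ of $i$ for $j$ give period $d'-d$ on a segment of length $2t_j+1$. By Lemma \ref{lm:period}, at most one offset of $i$ for $j$ is smaller than $t_j/D$.

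The {\em critical numbers} are the lengths of the bands, the numbers $t_j$ and $t_j/D$, and the offsets for $j$ smaller than $t_j/D$. There are $O(m^2)$ of them. Let $\Lambda\ge4mD$ be a multiple of $4$, of size $2^{\poly(m)}$, to be fixed below. Choose $\delta=\Lambda^{2k}$, with $1\le k=O(m^2)$, so that $[\delta,\Lambda\delta]$ contains no critical number. Put $r=\Lambda\delta/4$.

Every band is either {\em narrow}, of length less than $\delta$, or {\em wide}, of length greater than $4r$. An end $j$ of a wide band is {\em dependent} if $t_j>4r$. In that case $t_j/D>4r$ as well, so every offset for $j$ is less than $\delta$ or greater than $4r$. The other ends of wide bands are {\em independent}. They have no superfluous links of depth $\delta$ or more.

\begin{lemma}\label{lm:length}
For a suitable $\Lambda$ we have $L\le r$. In particular, $L\le2^{\poly(m)}$.
\end{lemma}

\begin{proof}
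\step1{A family of relabellings} The {\em core} of a wide band is its restriction to the points at distance at least $r$ from both ends. Apply Lemma \ref{lm:tiles} to the cores. Let $Z$ contain the endpoints of all sections and bases, and the points of wide bases at distances $\delta$, $2\delta$, $r$ from their ends. Distinct points of one orbit have the same $r$-neighbourhood up to orientation. By Lemma \ref{lm:period},
\begin{equation}\label{eq:tiles}
\text{a segment of length $l$ meets } O\bigl(m(1+Dl/r)\bigr)\text{ tiles}.
\end{equation}

{\em Freeze} a class if it is reversed, or if one of its tiles lies in the section of a constant, in a narrow base, or within $2\delta$ of an end of a wide base. Write $|T|$ for the length of the tiles of a class $T$. The frozen classes have total length $O(m\delta)$.

We consider the following relabellings. Frozen tiles keep their letters. Each other class is oriented and receives an element of $U$. This element is placed on the first unit edge of each of its tiles, and the remaining edges get $1$. Then the two edges of a link have equal labels if the link lies in a narrow band, has depth less than $2\delta$, or has depth at least $r$.

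For an end $j$ of a wide band, let $E_j$ be the condition that the segments between distances $\delta$ and $r$ from $j$ have equal labels in the two bases. It is an equation in the classes. If all $E_j$ hold and every class keeps its value of $\rho$, the relabelling is admissible.

\step2{The equations of dependent ends follow from the others} Let $j$ be dependent. Its chain carries the segment of $E_j$ from one base to the other. At a link with offset $d$ of $i$, this segment lies between distances $\delta+d$ and $r+d$ from $i$, and at distance at least $r$ from the opposite end. If $d>4r$, the label is preserved there. If $d<\delta$, it is preserved provided $E_i$ holds, because the links in $[\delta,\delta+d]$ and $[r,r+d]$ preserve labels. In this second case write $j\to i$.

It suffices to show that these arrows form no cycle. An arrow $j\to i$ says that the word read inwards from $j$ for $4r$ steps also occurs at distance $d$ from $i$. A simple cycle has total offset $d<2m\delta$. If $d>0$, we get period $d$ on a segment of length $4r-2m\delta\ge2m\delta D$, contrary to Lemma \ref{lm:period}. If $d=0$, the numbers of the ends decrease all along the cycle, which is impossible.

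\step3{Reduction to a quadratic system} Take the equations of the independent ends. As long as some unfrozen class occurs exactly once in them, set aside the equation containing it and call the class {\em eliminated}. Let $J$ be the set of ends whose equations remain. Let $k_T$ be the number of occurrences of $T$ in these equations. Below, sums are over classes with $k_T\ge1$. We have
$$
\sum k_T|T|=2(r-\delta)|J|.
$$

Consider the $(r-\delta)|J|$ links of depth in $[\delta,r)$ that belong to ends in $J$. Regard them as edges of a graph whose vertices are the orbits of unoriented unit edges under the cores. They meet at most $\sum|T|$ vertices. Call a link {\em exceptional} if the $\delta$-neighbourhood of its edge spells a word equal to its own inverse. Two such neighbourhoods with centres at distance $d\le\delta$ give period $2d$ on a segment of length $2\delta$. By Lemma \ref{lm:period}, an end has at most $Dr/\delta+1\le\delta$ exceptional links in this range.

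The other links form a forest. Indeed, take the last link of a cycle. The rest of the cycle, together with links in cores, is a chain of earlier links. It joins the two edges of this link with either the right or the wrong orientation. In the first case the link is superfluous, and in the second it is exceptional. Therefore $(r-\delta)|J|\le\sum|T|+2m\delta$, that is,
$$
\sum(k_T-2)|T|\le4m\delta .
$$
All classes with $k_T=1$ are frozen. It follows that the sum of $k_T|T|$ over the classes that are frozen or have $k_T\ge3$ is $O(m\delta)$.

\step4{Shortening} Let the classes that are frozen or have $k_T\ge3$ keep their words. The equations indexed by $J$ then form a system as in Proposition \ref{prop:quadratic}, with $c=O(m\delta)$. That proposition gives new values of length $2^{\poly(m)}\delta$ to their remaining classes. Give every other class that is neither frozen nor eliminated a word of length less than $|Q|$ with the same value of $\rho$.

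Finally, compute the eliminated classes from their equations in reverse order. Their values of $\rho$ are preserved automatically. There are at most $2m$ of these equations, and by \eqref{eq:tiles} each has $O(mD)$ factors. So all new values have length $2^{\poly(m)}\delta$.

Suppose that $L>r$. By \eqref{eq:tiles}, the new labels of the sections have total length at most $2^{p(m)}\delta L/r=2^{p(m)+2}L/\Lambda$, where the polynomial $p$ does not depend on $\Lambda$. Taking $\Lambda>2^{p(m)+2}$, we contradict the minimality of $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:free}]
Apply Lemma \ref{lm:tiles} to the whole bands. A class that is not reversed and does not contain a constant can be relabelled by any word with the same value of $\rho$. By minimality, its length is less than $|Q|$. Hence the unit edges fall into $O(m)$ orbits under the bands.

Let $w$ be the concatenation of the words of all sections and of their inverses. Mark, in both copies, one edge from each orbit and all edges adjacent to endpoints of sections or bases. A subword with no marked letter is carried along by every band that moves its first letter. So every subword of $w$ has an occurrence containing one of the $O(m)$ marked positions. Kempa and Prezza \cite{KP} proved that a word with $\gamma$ such positions has a program of size $O(\gamma\log^2|w|)$. By Lemma \ref{lm:length}, $w$ has a program of polynomial size, and so do its subwords.
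\end{proof}

\section{Twisted equations on graphs}\label{sec:twisted}

Let a finite group $Q$ act on a graph $\cG$ with finitely many vertices and any number of edges. In a {\em twisted system} the unknowns are paths with prescribed endpoints. The equations relate products of edges and expressions $q(x)^{\pm1}$, $q\in Q$, and are read in the fundamental groupoid. Programs for paths start from edges. Allowing them to apply elements of $Q$ changes their size by a factor of at most $|Q|$.

\begin{proposition}\label{prop:twisted}
A solvable twisted system of length $n$ has a solution computed by a program of size $\poly(n)$. The polynomial depends only on $|Q|$ and the number of vertices.
\end{proposition}

\begin{proof}
\step1{Free actions} Suppose that $Q$ acts freely on oriented edges. Adjoin the elements of $Q$ to the fundamental groupoid as arrows between $v$ and $qv$. The system becomes an ordinary one, with prescribed images of the unknowns in $Q$.

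A vertex group of the new groupoid acts on a tree, with finite stabilizers of vertices and trivial stabilizers of oriented edges. So it is a free product of finite groups and a free group. Since the number of vertices is fixed, its natural generators are bounded products of edges and elements of $Q$. Conversely, edges have bounded length in these generators. Theorem \ref{thm:free} applies.

\step2{The induction} In general, triangulate the system and add unknowns for the cancelling subpaths. Then reduced paths satisfy it literally. List the conjugacy classes of subgroups of $Q$ by decreasing order. A path of length at least $2$ has {\em level} $k$ if its stabilizer lies in the $k$-th class. Shorter paths have level $0$. Passing to a subpath does not raise the level.

We prove the assertion for systems satisfied literally by reduced paths of level at most $k$, by induction on $k$. The case $k=0$ is trivial. Subdivide both sides of each equation at all junctions and add unknowns for subpaths. We may then assume that all equations have the form $x=yz$, $x=q(y)$, $x=y^{-1}$, or set $x$ equal to a path of length at most $1$.

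Let $H$ belong to the $k$-th class, and let $N$ be its normalizer. Call unknowns and paths of level $k$ {\em top}, and the others {\em lower}. After translating unknowns, we may assume that an equation containing a top unknown has one of the first three forms, with $x$ top, all values fixed by $H$, and $q\in N$.

\step3{Slices} A nonempty $H$-fixed path is {\em full} if its stabilizer is exactly $H$. Cut a top path at both ends of each of its minimal full subpaths. Call the resulting parts {\em slices}. A slice without its last edge is not full, so each slice is a product of two lower paths.

At most $|Q|$ minimal full subpaths contain a given edge $e$. Indeed, their initial parts up to and including $e$ have distinct stabilizers, by minimality, and these form a chain. Consequently, a minimal full subpath has at most $2|Q|$ cuts in its interior.

Decorate each slice with the $2|Q|+1$ slices on either side, or as many as there are. The decoration contains a full subpath, so a decorated slice has stabilizer $H$. Take the decorated slices of all top paths with stabilizer $H$ as the edges of a graph $\cG_1$ on the $H$-fixed vertices. The group $N/H$ acts freely on its oriented edges.

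A top path $x$ gives a path $\theta(x)$ in $\cG_1$, and $\theta$ commutes with $N$ and with reversal. Forgetting decorations is a map $\pi$ with $\pi\theta(x)=x$. If $x=yz$, at most $|Q|$ minimal full subpaths of $x$ cross the junction. Hence
\begin{equation}\label{eq:split}
\theta(x)=agb,\qquad\theta(y)=ae,\qquad\theta(z)=fb,\qquad\pi(g)=\pi(e)\pi(f),
\end{equation}
where $e,f,g$ have bounded length. If $y$ is lower, we take $a$ empty, omit the second equality, and read $\pi(e)$ as $y$. The same applies to $z$.

\step4{Solving} Form a twisted system on $\cG_1$, with unknowns for the paths $\theta(x)$, $a$, $b$ and with constants $e,f,g$. It consists of the first three equalities of \eqref{eq:split} and the equations $x=q(y)$, $x=y^{-1}$ between top unknowns. By Step 1 it has a solution with a program of polynomial size. Let $\mathcal E$ be the set of edges used by this system or this program, closed under $N$ and reversal.

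Now form a system on $\cG$. Its unknowns are the old lower unknowns and the two lower factors of each $\pi(e)$, $e\in\mathcal E$. Its equations are the old ones without top unknowns, the last equalities of \eqref{eq:split}, and the equations saying that $\pi$ commutes with $N$ and with reversal on $\mathcal E$. It is satisfied literally by reduced paths of level less than $k$. By induction it has a solution with a program of polynomial size. This solution defines a new map $\pi'$ on $\mathcal E$. Applying $\pi'$ to the solution on $\cG_1$ gives values of the top unknowns that satisfy all the original equations.
\end{proof}

\begin{corollary}\label{cor:tree}
Let $V$ act on a tree with finite vertex stabilizers and finitely many orbits of vertices. Let $|v|$ be the displacement of a base vertex, and count a constant $v$ with length $|v|+1$. Let $\rho\colon V\to Q$ be a surjection onto a finite group with torsion-free kernel.

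If a system of length $n$ has a solution $h$, then it has a solution $h'$ with $\rho h'=\rho h$ computed by a program of size $\poly(n)$ from a set $B=B_0\cup\{t_q\}_{q\in Q}$ with the following properties.
\begin{enumerate}
\item[(i)] $B$ consists of $\poly(n)$ elements of bounded length, and each constant $v$ is a word of length $O(|v|+1)$ in $B$.
\item[(ii)] $B_0$ freely generates a subgroup of $\ker\rho$, $\rho(t_q)=q$, and $t_1=1$.
\item[(iii)] For $q\in Q$ and $b\in B$ there is a relation $t_qb=w_{q,b}\,t_{q\rho(b)}$, where $w_{q,b}$ is a word of bounded length in $B_0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The kernel acts freely. Let $\cG$ be the quotient of the tree by it, with base vertex $o$. Then $V$ is the group of pairs $(\gamma,q)$, where $\gamma$ is a homotopy class of paths from $o$ to $qo$. Fixing the second components turns the system into a twisted one, and we apply Proposition \ref{prop:twisted}. Take a connected $Q$-invariant subgraph of polynomial size containing all vertices and all edges used. A spanning tree of it provides $B_0$ and the $t_q$.
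\end{proof}

The relations (iii) rewrite a program over $B$ with trivial image in $Q$ as a program over $B_0$. Whether the latter computes a freely trivial word can be tested in polynomial time \cite{Loh}. So one can check in polynomial time that the equations, evaluated at $h'$, are consequences of these relations.

\section{Canonical paths in the curve graph}\label{sec:canonical}

Let $Y$ be a compact connected oriented surface with marked points, such that the complement of the marked points has negative Euler characteristic. Its {\em complexity} $\xi(Y)$ is the number of curves in a pants decomposition. Parametrize the boundary circles by $\mathbb R/\Z$, following the orientation. Let $\cM(Y)$ be the group of isotopy classes of orientation-preserving homeomorphisms that permute the marked points and the parametrized circles.

The boundary twists generate a free abelian normal subgroup $K$, whose elements we write as $T^t$ with $t$ an integer vector. The quotient $\Gamma=\cM(Y)/K$ has finite index in the mapping class group of a punctured surface. It is virtually torsion-free.

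Suppose $\xi(Y)\ge1$. Let $X$ be the curve graph, which is the Farey graph if $\xi(Y)=1$, and fix a vertex $o$. The group $\Gamma$ acts on $X$ with finitely many orbits of edges. Two vertices at distance at least $3$ have finite common stabilizer. We use three further facts.

(F1) $X$ has $\delta$-slim triangles for some $\delta$ \cite{MM1}.

(F2) There is an invariant family of {\em tight} geodesics, joining every two vertices, and there are constants $k_0,K_0$ with the following property. Let $c$ lie on a geodesic $[a,b]$, at distance greater than $r+k_0$ from $a$ and $b$. Then at most $K_0$ vertices within $2\delta$ of $c$ lie on tight geodesics between the $r$-balls about $a$ and $b$. This is Bowditch's theorem \cite{Bow}; see also \cite{W1}.

In the Farey graph we call all geodesics tight. They must pass through endpoints of separating edges chosen shortly before and after $c$. The number of geodesics between two vertices is bounded in terms of their distance, so (F2) holds here too.

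(F3) For each $R$ there are $R'$ and a finite list of finite subgroups $H_i\le\Gamma$ with the following property. A finite subgroup $H$ preserving a nonempty set $A\subseteq X$ of diameter at most $R$ has the form $gH_ig^{-1}$, where $d(go,A)\le R'$.

To see this, recall that Durham, Minsky and Sisto \cite{DMS} assign to any $k$ points of a mapping class group a barycentre. It is permutation invariant, coarsely equivariant, and lies in their hierarchical hull. The order of $H$ is bounded. Choose $g_0$ with $g_0o$ near $A$, and let $g$ be the barycentre of $Hg_0$. Then $go$ is near $A$, and $g^{-1}Hg$ lies in a fixed finite ball.

\begin{proposition}\label{prop:lift}
There are a group $V$ acting on a tree with finite vertex stabilizers and finitely many orbits of vertices, and a surjection $\pi\colon V\to\Gamma$, with the following properties. The map $\pi$ is injective on finite subgroups, and $d(o,\pi(v)o)=O(|v|+1)$. Given $n\ge2$ triples $(x,y,z)$ in $\Gamma$ with $xyz=1$, one can choose preimages $\tilde g\in V$ of all $g\in\Gamma$ so that
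\begin{enumerate}
\item[(i)] $\widetilde{g^{-1}}=\tilde g^{-1}$ and $|\tilde g|=O(d(o,go)+1)$;
\item[(ii)] for each triple, $\tilde x=ac_1b^{-1}$, $\tilde y=bc_2d^{-1}$, $\tilde z=dc_3a^{-1}$ with $a,b,d,c_i\in V$ and $|c_i|=O(\log n)$.
\end{enumerate}
\end{proposition}

\begin{proof}
\step1{Cylinders} Let $(a|b)_u$ denote the Gromov product. For a small fixed $\varepsilon>0$ put
$$
\eta_u(a,b)=\inf\sum_{i=1}^k e^{-\varepsilon(x_{i-1}|x_i)_u},
$$
the infimum being over all sequences $a=x_0,\dots,x_k=b$ with $k\ge1$. As in the construction of visual metrics \cite[III.H.3]{BH},
$$
\tfrac12e^{-\varepsilon(a|b)_u}\le\eta_u(a,b)\le e^{-\varepsilon(a|b)_u},\qquad|\eta_u(a,b)-\eta_u(a,c)|\le e^{-\varepsilon(b|c)_u}.
$$
So $\eta_u(a,b)\ge1/2$ for $u\in[a,b]$. Also, $\eta_u(a,b)>1/4$ implies that $u$ lies within a fixed distance $r$ of $[a,b]$.

Fix $l$ large compared with $r,k_0,\delta$. Let $\omega_{ab}(v)$ be the supremum of $\min\{\eta_u(a,b),\eta_{u'}(a,b)\}$ over all tight geodesics from $u$ to $u'$ that pass through $v$ and satisfy $l\le d(u,v),d(v,u')\le3l$. It is $0$ if there are none. For $1/4\le\theta<1/2$ put
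$$
Z_\theta(a,b)=\{v\mid\omega_{ab}(v)>\theta\}.
$$
This set is equivariant and symmetric in $a,b$. It lies in the $2\delta$-neighbourhood of $[a,b]$. It comes within $2\delta$ of every vertex of $[a,b]$ at distance at least $2l$ from the ends: join two vertices of $[a,b]$ at distance $2l$ on either side by a tight geodesic.

It has boundedly many points within $2\delta$ of any vertex $c\in[a,b]$. Indeed, $u$ and $u'$ lie in $r$-balls about vertices of $[a,b]$ on opposite sides of $c$. There are boundedly many such pairs of vertices, and (F2) applies to each pair.

\step2{The choice of $\theta$} Consider a triangle with vertices $a,b,c$, and put $t=(b|c)_a$. If $d(a,v)\le t-s$, then $(b|c)_u\ge s-3l$ for all $u$ within $3l$ of $v$. Hence
$$
|\omega_{ab}(v)-\omega_{ac}(v)|\le e^{-\varepsilon(s-3l)}.
$$
The sets $Z_{1/4}(a,b)$ and $Z_{1/4}(a,c)$ have boundedly many points at each distance from $a$. Sum over these distances. The values of $\theta$ for which $Z_\theta(a,b)$ and $Z_\theta(a,c)$ differ in the ball of radius $t-s$ about $a$ form a set of measure $O(e^{-\varepsilon s})$. So for some $s=O(\log n)$, one value of $\theta$ avoids these sets at all corners of the $n$ triangles $(o,xo,xyo)$. Fix this value.

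\step3{Slices} We order the cylinder as in \cite{RS}. Fix a large constant $L$. For $v,v'\in Z_\theta(a,b)$ write $v\ll v'$ if $d(v,v')>L$ and $d(a,v)<d(a,v')$. Exchanging $a$ and $b$ reverses this relation. Put
$$
f(v)=\#\{v'\mid v'\ll v\}-\#\{v'\mid v\ll v'\}.
$$
If $d(a,v')>d(a,v)+L$, then $f(v')>f(v)$. The nonempty level sets of $f$, in increasing order, are the {\em slices}. They have bounded diameter, and consecutive slices are at bounded distance.

At a corner as in Step 2, the functions $f$ of the two sides differ by a constant on the ball of radius $t-s-2L$ about $a$. So the two sequences of slices agree until they come within $O(s)$ of the centre of the triangle.

A {\em window} is the union of $\kappa$ consecutive slices. Since cylinders have boundedly many points in balls of a given radius, we can fix $\kappa$ so that each window has diameter at least $3$. Windows are finite sets of bounded diameter with finite stabilizers. None of these bounds depends on $\theta$.

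\step4{The group $V$} Take the list from (F3), including the trivial subgroup. Let $\cK$ be the graph on the disjoint union of the sets $\Gamma/H_i$ in which distinct vertices $gH_i$, $g'H_j$ are adjacent if $d(gH_io,g'H_jo)$ is at most a large constant. It is connected, and its vertices include $\Gamma$ itself. By (F3), there is an equivariant map $p$ from the set of all possible windows to the vertices of $\cK$, with $p(A)$ at bounded distance from $A$.

Let $V$ be the group of lifts of the action of $\Gamma$ to the universal cover of $\cK$. Its elements are the homotopy classes of paths in $\cK$ from $1$ to vertices $g\in\Gamma$, and $\pi$ takes a path to its endpoint. The first assertions are clear.

Let $A_1,\dots,A_k$ be the windows of $Z_\theta(o,go)$. Let $\tilde g$ be the path $1,p(A_1),\dots,p(A_k),g$, with repeated consecutive vertices omitted. Then (i) holds. For each triple, the three paths form three legs and a central loop of length $O(s)$. Joining the inner end of each leg to an adjacent vertex of $\Gamma$ gives (ii).
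\end{proof}

\section{Cutting relations between reducible classes}\label{sec:cutting}

Fix one model $Y$ for each type of surface, and a finite generating set of $\cM(Y)$. For each orbit of nonempty multicurves in $Y$ fix a representative $\sigma$. Identify the pieces $Y_1,\dots,Y_k$ of $Y$ cut along $\sigma$ with their models. They have smaller complexity than $Y$.

Consider homeomorphisms $x_i$ between the pieces that induce a permutation of the boundary circles compatible with the gluing. Call this permutation the {\em pattern}. Each $x_i$ is an element of $\cM(Y_i)$, and together they give an element $\gamma_\sigma(x_1,\dots,x_k)$ of the stabilizer of $\sigma$. Every element of the stabilizer arises in this way. It is trivial precisely when the pattern is trivial and the $x_i$ are products of boundary twists, with exponent zero on $\partial Y$ and opposite exponents on the two sides of each curve of $\sigma$ \cite[Section 3.6]{FM}.

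\begin{definition}
A {\em mixed system} has integer unknowns and unknowns of finitely many {\em sorts} $Y$. An unknown of sort $Y$ ranges over the elements of $\cM(Y)$ with a prescribed permutation of the boundary circles.

A {\em short letter} of sort $Y$ is a generator of $\cM(Y)$, a twist $T^t$ with unknown $t$, a {\em glued letter} $\gamma_\sigma(x_1,\dots,x_k)$ with unknown arguments and a given pattern, or the inverse of one of these.

The equations are of two types: linear equations over $\Z$, with coefficients written in binary, and equations $W=1$, where $W$ is a word in unknowns and short letters of one sort.
\end{definition}

If $\xi(Y)\ge1$, values of short letters move $o$ by a bounded distance. Conversely, $g\in\cM(Y)$ is a product of $O(d(o,go)+1)$ such values, because $X$ has finitely many orbits of edges.

We say that a system {\em certifiably implies} an equation if this implication has a certificate of polynomial size that can be checked in polynomial time.

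\begin{lemma}\label{lm:cutting}
Let $\xi(Y)\ge1$, and let $W=1$ be an equation of length $N$ in short letters of sort $Y$. Every solution of it extends to a solution of a mixed system of size $\poly(N)$, in sorts of smaller complexity, that certifiably implies $W=1$.
\end{lemma}

\begin{proof}
\step1{Filling loops} We attach finitely many orbits of $2$-cells to $X$ so that every closed path of length $N$ bounds a van Kampen diagram with $O(N)$ cells. If $\xi(Y)=1$, take the Farey triangles. If $\xi(Y)\ge3$, the curve complex is simply connected, and Webb \cite{W2} proved that its triangles satisfy such a linear inequality.

Let $\xi(Y)=2$. By hyperbolicity, it suffices to fill loops of bounded length by boundedly many cells. A loop that is not isometrically embedded splits into two shorter ones. So it is enough to show that isometric loops of a given length form finitely many orbits.

In this case $X$ has no triangles and no squares. Let $Y'$ be a proper essential subsurface, and let $w$ be an essential boundary curve of it, or its core if it is an annulus. A vertex that does not cut $Y'$ is equal or adjacent to $w$. If two vertices of an isometric loop have this property, then $w$ lies on the loop. Hence such vertices form an arc of the loop, and the vertices cutting $Y'$ form a path. So all subsurface projections between vertices of the loop are bounded in terms of its length. Their intersection numbers are then bounded \cite{CR}, which gives finitely many orbits.

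\step2{Frames} Fix a sufficiently large finite set of {\em standard} edges of $X$, and call their endpoints standard curves. A {\em frame} of an edge $e$ is an element $g\in\cM(Y)$ such that $g^{-1}e$ is standard. We may assume that the edges of each $2$-cell have a common frame.

A {\em transition} between standard curves $u'$ and $u$ is a word $csc'$, or the inverse of one, that takes one of them to the other. Here $c,c'$ belong to a fixed finite set, and $s$ is a twist or a glued letter. In the latter case we require $c'u'$ to belong to the multicurve of $s$. So the word takes $u'$ to $u$ for all values of the unknowns.

If $g,g'$ are frames of the same edge, then $g^{-1}g'$ is a value of a word that is a transition at both ends of the edge. For $\xi(Y)\ge2$, use the multicurve formed by the two ends. For $\xi(Y)=1$, use that edges have finite stabilizers in $\Gamma$.

Let $g_0,\dots,g_N=g_0$ be the partial products of $W$ at the given solution, and let $s_i=g_{i-1}^{-1}g_i$ be its letters. Join $g_{i-1}o$ to $g_io$ by a path of bounded length, whose edges have first the frame $g_{i-1}$ and then the frame $g_i$. Arrange that $s_i$ is a transition at the vertex where the frame changes. For a glued letter, take this vertex in $g_{i-1}\sigma=g_i\sigma$. For other letters take $g_io$.

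Fill the resulting loop by a diagram with $O(N)$ cells, and choose a frame for each cell. Every edge of the diagram now has a frame on each side. Write their quotient as a transition with new unknowns. Going around a vertex of the diagram, we read a product of transitions equal to $1$. Call it a {\em vertex relation}. The dual graph, together with an outer circle labelled $W$, is a van Kampen diagram for $W$ whose faces are the vertex relations. So these relations imply $W=1$ for all values of the unknowns. Their total length is $O(N)$.

\step3{Cutting} Cut $Y$ along each standard curve, and identify the pieces with models. A transition induces maps between the pieces. Each of these is a word of bounded length in short letters and unknowns of smaller complexity, with boundedly many auxiliary equations. Indeed, the remaining curves of the multicurve of $s$ form a multicurve in the cut surface, which differs from a chosen representative by a fixed homeomorphism. There are finitely many cases, and they can be tabulated.

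A vertex relation has trivial pattern. It holds if and only if the induced product on each piece is a boundary twist and the exponents satisfy the linear conditions stated at the beginning of the section. These equations form the required system. The diagram is the certificate.
\end{proof}

\section{Bounding solutions}\label{sec:proof}

\begin{proposition}\label{prop:eliminate}
Let $\Sigma$ be a solvable mixed system of size $n$, and let $Y$ be one of its sorts of greatest complexity. There are a solvable mixed system $\Sigma'$ of size $\poly(n)$, in which the sort $Y$ is replaced by sorts of smaller complexity, and programs of size $\poly(n)$ with the following property. The programs express the unknowns of sort $Y$ through short letters in the unknowns of $\Sigma'$, and under this substitution $\Sigma'$ certifiably implies $\Sigma$.
\end{proposition}

\begin{proof}
Unknowns of sort $Y$ are not arguments of glued letters, by the choice of $Y$. Fix a solution. If $\xi(Y)=0$, then $\Gamma$ is finite. Write each unknown of sort $Y$ as $T^t$ times a fixed coset representative, and the equations of this sort become linear. So let $\xi(Y)\ge1$. We may assume that the equations of sort $Y$ have the form $xyz=1$ or $x=s$, where $s$ is a short letter or $1$.

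\step1{Lifting} Take $V$ from Proposition \ref{prop:lift} and put
$$
\hat V=\{(v,g)\in V\times\cM(Y)\mid\pi(v)=gK\}.
$$
This is an extension of $V$ by $K$. Apply the proposition to the equations $xyz=1$. Each unknown $x$ gets a value $\hat x\in\hat V$, consisting of its canonical lift and its given value.

Choose preimages in $\hat V$ of the elements $a,b,d$ for each triple, and define $\hat c_i\in\hat V$ by the equalities in (ii). We obtain a solvable system $\Sigma_1$ in $\hat V$. It consists of the equations
$$
x=a\hat c_1b^{-1},\qquad y=b\hat c_2d^{-1},\qquad z=d\hat c_3a^{-1}
$$
for the triples, and the equation $x=\hat x$ for each equation $x=s$. The images of its constants in $V$ have length $O(\log n)$. In $\cM(Y)$ these constants satisfy
\begin{equation}\label{eq:side}
\hat c_1\hat c_2\hat c_3=1,\qquad\hat x=s .
\end{equation}
Together, $\Sigma_1$ and \eqref{eq:side} imply the equations of sort $Y$.

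\step2{Boundary twists} Choose a torsion-free normal subgroup of finite index $N$ in $\Gamma$ that fixes every boundary circle. Its preimage $F$ in $V$ is free and acts trivially on $K$. So the preimage of $F$ in $\hat V$ is $K\times F$. We now write $K$ additively. The transfer of the projection $K\times F\to K$ is a crossed homomorphism
$$
\tau\colon\hat V\to K,\qquad\tau(k)=Nk\quad(k\in K).
$$
The permutation of the boundary circles and $\tau$ modulo $N$ define a homomorphism from $\hat V$ to a finite group, and it kills $K$. Combine it with $V\to V/F$ to get a homomorphism $\rho$ from $V$ onto a finite group $Q$, with torsion-free kernel. All these data depend only on $Y$.

Apply Corollary \ref{cor:tree} to the image of $\Sigma_1$ in $V$. We get a set $B$ and a solution computed from $B$ by a program of polynomial size. Since $\rho$ is preserved, we can lift the new value of each unknown to $\hat V$ so that it has the same value of $\tau$ and the same permutation as the old one. At these lifts, each equation of $\Sigma_1$ evaluates to an element of $K$ on which $\tau$ vanishes. So the lifts satisfy $\Sigma_1$.

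Choose preimages in $\hat V$ of the elements of $B$. Each unknown of $\Sigma_1$ now has the form $T^tw$, where $w$ is a word in $B$ given by a program. Each constant has this form with $w$ of length $O(\log n)$. We regard all these vectors $t$ as new integer unknowns.

\step3{The new system} An element $b\in B$ has bounded length. So its image in $\cM(Y)$ is a value of a word $s(b)$ of bounded length in short letters, which we write with new unknowns. Introduce also an unknown vector $\tau_b$, whose value is $\tau(b)$.

Let $E=K\rtimes F_B$, where $b$ acts on $K$ by the permutation prescribed for $s(b)$. Any values of the unknowns define a homomorphism $s\colon E\to\cM(Y)$. They also define a crossed homomorphism $\tau\colon E\to K$, by $\tau(b)=\tau_b$ and $\tau(k)=Nk$. Impose the following equations.
\begin{enumerate}
\item[(a)] $s(r)=T^{t_r}$ and $\tau(r)=Nt_r$, with a new unknown vector $t_r$, for each relator $r$ in Corollary \ref{cor:tree}(iii) and for the relator $t_1$.
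\item[(b)] $\tau(W)=0$ for each equation $W=1$ of $\Sigma_1$, after the substitution from Step 2.
\item[(c)] The equations \eqref{eq:side}, with the constants replaced by their expressions.
\end{enumerate}
The equations (b) are linear. Their coefficients are computed along the programs and have polynomially many digits. By Step 2, these equations are solvable together with the equations of $\Sigma$ that are not of sort $Y$.

Conversely, take any solution of (a)--(c). The elements $\omega\in E$ with $s(\omega)\in K$ and $\tau(\omega)=Ns(\omega)$ form a normal subgroup. It contains $K$, and by (a) it contains all the relators. It therefore contains each word $W$ from (b). Hence $s(W)=1$. With (c), this gives all the equations of sort $Y$. The permutations of the boundary circles are the prescribed ones, since $\rho$ was preserved.

This implication is certified by the list of relators and the programs, using the test described after Corollary \ref{cor:tree}. The equations of sort $Y$ in (a) and (c) contain only short letters. Replace them by the systems from Lemma \ref{lm:cutting} to obtain $\Sigma'$.
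\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:bound}]
The torus has the same mapping class group as the torus with one marked point. In the other cases of nonnegative Euler characteristic the group is finite or cyclic, and both theorems are elementary. So we may assume that $\cM(S)$ is defined. A system in $\Mod(S)$ is then a mixed system of sort $S$, with trivial prescribed permutations.

Only finitely many types of surfaces arise from $S$ by cutting. After a bounded number of applications of Proposition \ref{prop:eliminate}, we reach a solvable linear system over $\Z$ of polynomial size. It has a solution with polynomially many digits.

Now reverse the substitutions. A twist $T^t$ has a program of polynomial size by repeated squaring. A glued letter is the product of a fixed element and images of elements of the finite-index subgroups $\Mod(Y_i)\le\cM(Y_i)$ under fixed homomorphisms. So programs for its arguments give a program for it. At each stage the size grows polynomially, and we end with a solution in $\Mod(S)$.
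\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:np}]
The successive mixed systems, the certificates of the implications between them, and the final integer solution form a certificate of solvability. Thus the problem is in NP.

For hardness, let $a$ be pseudo-Anosov. The group $K$ is central in $\Mod(S)$. The centralizer of $a$ contains $\langle a\rangle K$ as a central subgroup of some finite index $N$ \cite{McC}. On this centralizer, $y\mapsto y^N$ is the transfer homomorphism to $\langle a\rangle K$. Modulo $K$, its image is generated by a nontrivial power $a_1$ of $a$.

Choose $b$ so that no nontrivial powers of $a$ and $b^{-1}ab$ commute modulo $K$. The equations
$$
[y,a]=1,\qquad x=y^N,\qquad[x,\,b^{-1}xa_1^{-1}b]=1
$$
force $x\in K$ or $x\in a_1K$, and both cases occur. For three such unknowns, the equation $[xx'x''a_1^{-1},\,b^{-1}ab]=1$ says that exactly one of them lies in $a_1K$. This is a polynomial reduction from positive one-in-three satisfiability, which is NP-complete \cite{Sch}.
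\end{proof}

\end{document}
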